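\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Fc{\mathcal{F}}
\def\Om{\Omega}
\def\om{\omega}
\def\eps{\varepsilon}
\def\Ab{\overline{A}}
\def\Uh{\widehat{U}}
\def\one{\mathbf{1}}

\title{An approximation scheme for preemptive stochastic scheduling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the preemptive scheduling of independent random jobs with release dates on identical machines, where the aim is to minimize the expected total weighted completion time. For general discrete distributions, the best known approximation ratio has been $2$ since the work of Megow and Vredeveld in 2006. We construct a randomized policy whose cost is within a factor $1+\eps$ of that of the best adaptive policy, and whose running time is $f(\eps)$ times a fixed polynomial in the input size. The number of machines is part of the input and no bound on the variances is needed. Jobs may also reveal information and deliver partial results during their service. The main tool is the Bank--El Karoui representation, which replaces the reward of each job by a monotone process. We use it first to show that an additive approximation on a finite horizon is enough, and then to reduce the latter to a control problem for a bounded number of jobs when the machines are few.
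\end{abstract}

\noindent\textbf{MSC2020 subject classification:} 90B36, 60G40, 68W25

\section{Introduction}

Stochastic scheduling deals with the allocation of machines to jobs whose processing times are known only in distribution. One of its basic problems has $m$ identical machines and $n$ jobs. Job $j$ comes with a release date $r_j$, a weight $w_j$ and the law of its processing time $S_j$, and the $S_j$ are independent. A job may be interrupted at any moment and resumed later on any machine, and $S_j$ becomes known only when the job ends. With $C_j$ the completion time of job $j$, one looks for
$$
	\inf_{\pi}~ \E\Big[\sum_{j=1}^n w_j C_j\Big],
$$
where $\pi$ runs over all policies that do not anticipate the future. The usual notation for this problem is $P\,|\,r_j,\mathrm{pmtn}\,|\,\E[\sum w_jC_j]$.

On one machine and without release dates, an index rule is optimal, see Sevcik \cite{Sevcik} and Gittins \cite{Gittins}. For parallel machines, Weiss \cite{Weiss} bounded the additive loss of this rule, and related bounds for queues are due to Scully, Grosof and Harchol-Balter \cite{SGH} and to Hong and Scully \cite{HS}. With release dates, the problem is strongly NP-hard already for one machine and known processing times, see Labetoulle, Lawler, Lenstra and Rinnooy Kan \cite{LLLR}. The deterministic problem has a polynomial-time approximation scheme by Afrati et al.\ \cite{Afrati}. For arbitrary discrete distributions, Megow and Vredeveld \cite{MV06,MV14} gave an index policy with ratio $2$, which also works online. This is still the guarantee quoted in the recent survey of Scully and Terenin \cite{ST}. As far as we know, it has remained open whether the stochastic problem has an approximation scheme, or even any constant ratio below $2$.

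In this paper we show that it has an efficient approximation scheme (Theorem \ref{thm:main}). By the hardness result above, one cannot expect a fully polynomial one. The theorem holds in a wider model, which includes the following situations.
\begin{itemize}
	\item A job may consist of stages, and the outcome of a stage may change the law of the remaining work. Examples are a test followed by a repair, or a branching program as in Lindermayr, Sch\"afer, Schl\"oter and Stougie \cite{LSSS}.
	\item A job may be a chain of tasks with their own weights and with dependent processing times.
	\item The completion time $C_j$ may be replaced by $C_j^p$, or by another nondecreasing cost whose growth is at most polynomial in the sense of Assumption \ref{assum:g}.
\end{itemize}

Let us also mention the non-preemptive problem, for which we refer to M\"ohring, Schulz and Uetz \cite{MSU} and to the hardness results of Moseley, Pruhs, Uetz and Zhou \cite{MPUZ}. For Bernoulli jobs, Antoniadis, Hoeksma, Schewior and Uetz \cite{AHSU} found an approximation scheme when the number of distinct sizes is bounded, and Hwang \cite{Hwang} a quasi-polynomial one. The preemptive optimum is a different benchmark, which can be smaller by a factor of order $n$ (Example \ref{ex:preempt}), because a policy can probe many jobs and return to them later. The possibility of returning also separates our problem from those treated by the schemes of Bhalgat, Goel and Khanna \cite{BGK} and Fu, Li and Xu \cite{FLX}, where an item is tried at most once.

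Our approach comes from the work of He, Tan and Zou \cite{HTZ} on exit contracts. There, a principal offers one reward process to several agents, each of whom answers by solving an optimal stopping problem. They use the representation theorem of Bank and El Karoui \cite{BEK} to replace the reward by a monotone process whose passage times are the answers of all the agents. The two levels of their problem then merge into one control problem. We make the same substitution in every job. The best use of a given amount of machine time is then to run all jobs until their monotone processes pass a common level. This holds outcome by outcome, so the amount may itself be random.

We draw two consequences. First, in time $3\Delta$ one can bring the expected unfinished weight down to what the best policy leaves at time $\Delta$. After such a phase we can afford errors that are small compared with the \emph{total} unfinished weight. Second, all but a bounded number of jobs carry a small share of that weight. On few machines, the response of these light jobs to the capacity they receive is nearly deterministic, and only a control problem for the heavy jobs is left. On many machines, it is enough to impose the capacity constraint in expectation.

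Several ingredients are known. The monotone process is the lower envelope of the Gittins index, that is, the prevailing charge of Weber \cite{Weber}; its link with \cite{BEK} is explained by Bank and F\"ollmer \cite{BF}, and it underlies the bounds in \cite{MV14,SGH}. Geometrically growing deadlines were used by Hall, Schulz, Shmoys and Wein \cite{HSSW}. Restarting at randomly shifted, widely separated times follows Sitters \cite{Sitters}, who treated deterministic latency problems. The relaxation for many machines is in the manner of Whittle \cite{Whittle}, and we solve the control problem by the sampling method of Kearns, Mansour and Ng \cite{KMN}.

Section \ref{sec:problem} states the problem and the main result, and develops the representation of the jobs. Section \ref{sec:finite} solves a finite-horizon version up to an additive error. Section \ref{sec:proof} combines the two. The Appendix proves the versions of the representation theorem and of the sampling method that we need.

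\section{The scheduling problem and its representation}
\label{sec:problem}

\subsection{Formulation and main result}

\subsubsection{The jobs}

An \emph{instance} consists of $m \ge 1$ machines and $n$ jobs. Job $j$ has a release date $r_j \ge 0$, a weight $w_j \ge 0$ and a finite rooted tree. Every inner node carries a positive duration and a probability distribution on its children. Every node except the root carries a nonnegative prize, and the prizes along each path from the root to a leaf add up to $w_j$. The trees are given explicitly, and all numbers are rational and written in binary.

A job starts at its root. When it has been served for the duration of its current node, it moves to a random child. The scheduler observes this child and collects its prize. Service at a leaf is allowed and has no effect. The \emph{age} of a job is the amount of service it has received.

Let $\Om_j$ be the set of paths of job $j$, and equip $\Om := \prod_j \Om_j$ with the product law. We denote by $\Fc^j_a$ the $\sigma$-field on $\Om_j$ generated by the node occupied at age $a$, and by $R_j(a)$ the sum of the prizes collected up to age $a$. Both are taken right-continuous in $a$. Two outcomes \emph{agree up to the ages} $(a_j)_j$ if each job $j$ occupies the same node at age $a_j$ in both.

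A processing time $S_j$ with values $0 < s_1 < \dots < s_k$ corresponds to a path of $k$ inner nodes. The $i$-th one has duration $s_i - s_{i-1}$, where $s_0 := 0$, and leads to a leaf with prize $w_j$ with probability $\P[S_j = s_i \,|\, S_j \ge s_i]$.

\subsubsection{The scheduler's problem}

\begin{definition} \label{def:policy}
A deterministic \emph{policy} gives the ages $x(t,\om) = (x_j(t,\om))_j$ at all times $t \ge 0$, in such a way that:
\begin{itemize}
	\item[(i)] each $x_j(\cdot,\om)$ is nondecreasing, $1$-Lipschitz and zero on $[0,r_j]$, and $\sum_j x_j(\cdot,\om)$ is $m$-Lipschitz;
	\item[(ii)] if $\om'$ agrees with $\om$ up to the ages $x(t,\om)$, then $x(\cdot,\om') = x(\cdot,\om)$ on $[0,t]$;
	\item[(iii)] all prizes on the realized paths are eventually collected.
\end{itemize}
A randomized policy is a deterministic one chosen with coins independent of $\om$. A \emph{procedure} is defined in the same way on a bounded time interval, with all release dates set to zero and without (iii).
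\end{definition}

The definition allows jobs to share a machine. Our own policy will not do so, and will preempt finitely often. For a policy $\pi$, define a measure $\mu^\pi$ and the expected unfinished weight $U^\pi$ by
$$
	\mu^\pi([0,t]) ~:=~ \E\Big[\sum_j R_j(x_j(t))\Big],
	\qquad
	U^\pi(t) ~:=~ \mu^\pi((t,\infty)).
$$
Given a cost function $g$, the problem is
\begin{equation} \label{eq:problem}
	V ~:=~ \inf_\pi J(\pi), \qquad \mbox{where}~~ J(\pi) ~:=~ \int g(t)\, \mu^\pi(dt).
\end{equation}
For the jobs of the Introduction, $J(\pi) = \E[\sum_j w_j g(C_j)]$.

\begin{assumption} \label{assum:g}
The function $g : [0,\infty) \to [0,\infty)$ is nondecreasing, and for some integer $p \ge 1$ it satisfies $g(ct) \le c^p g(t)$ for all $c \ge 1$ and $t \ge 0$. At rational points it has rational values, computable in polynomial time.
\end{assumption}

In running times, an evaluation of $g$ and a draw from a given finite rational distribution count as one step.

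\begin{theorem} \label{thm:main}
Under Assumption \ref{assum:g}, for every $\eps > 0$ and every instance there is a randomized policy $\hat\pi$ with
$$
	J(\hat\pi) ~\le~ (1+\eps)\, V.
$$
One algorithm computes all decisions of $\hat\pi$, in total time $f(\eps,p)$ times a polynomial in the size of the instance. The polynomial does not depend on $\eps$.
\end{theorem}

\begin{remark}
$\mathrm{(i)}$ For $g(t) = t$, a running time polynomial in $1/\eps$ as well would imply $\mathrm{RP} = \mathrm{NP}$, by \cite{LLLR}.

$\mathrm{(ii)}$ Fixing the coins of $\hat\pi$ gives a deterministic policy, whose cost is at least $V$. By Markov's inequality, this cost is at most $(1+\sqrt\eps)V$ with probability at least $1-\sqrt\eps$.
\end{remark}

We will use two consequences of Definition \ref{def:policy}. For the second one, stop a policy or procedure at a fixed time, and let $a_j$ be the ages reached. The \emph{residual instance} has the same release dates. Its $j$-th tree is the subtree at the current node of job $j$, with the duration of that node reduced by the service it has already received.

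\begin{lemma} \label{lem:basic}
$\mathrm{(i)}$ For any policy or procedure, once $t$, the coins and the paths of the other jobs are fixed, $x_j(t)$ is a stopping time of $(\Fc^j_a)_{a \ge 0}$.

$\mathrm{(ii)}$ Given the past of the stopped policy, the jobs are distributed as in the residual instance. If $x$ is any deterministic policy for the original instance, then $(x_j(t) - a_j)^+$ defines a policy for the residual instance. For every $t$ and every outcome, it leaves no more unfinished weight at time $t$ than $x$ does.
\end{lemma}

\begin{proof}
$\mathrm{(i)}$ If $x_j(t,\om) \le a$, then changing the path of job $j$ after age $a$ does not change $x_j(t)$.

$\mathrm{(ii)}$ For fixed coins, the outcomes with a given past are those in which each job $j$ occupies a given node at age $a_j$. They form a product set, which proves the first claim. The new ages have increments no larger than those of $x$, and $a_j + (x_j(t)-a_j)^+ \ge x_j(t)$. This gives the three conditions of Definition \ref{def:policy} and the last claim.
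\end{proof}

\subsection{Decoupling the jobs}
\label{subsec:decoupling}

Fix a rational $\delta > 0$, and consider each job up to age $\delta$ only. The Bank--El Karoui representation (Theorem \ref{thm:BEK}) provides an adapted process $L_j \ge 0$ such that
\begin{equation} \label{eq:BEK}
	\E\big[R_j(\delta) - R_j(\alpha) \,\big|\, \Fc^j_\alpha\big]
	~=~
	\E\Big[\int_\alpha^\delta \min_{s \in [\alpha,a]} L_j(s)\, da \,\Big|\, \Fc^j_\alpha\Big]
\end{equation}
for all stopping times $\alpha \le \delta$. We introduce its running minimum and its passage times,
$$
	\rho_j(a) ~:=~ \min_{s \in [0,a]} L_j(s),
	\qquad
	X_j(\theta) ~:=~ \inf\{a : \rho_j(a) \le \theta\} \wedge \delta, \quad \theta \ge 0.
$$
The process $\rho_j$ is a nonincreasing right-continuous step function, computable in polynomial time. We say that work done on job $j$ at age $a < \delta$ has \emph{density} $\rho_j(a)$. Thus $X_j(\theta)$ is the amount of work of density greater than $\theta$ in job $j$. A \emph{stretch} is a maximal subinterval of $[0,\delta)$ on which $\rho_j$ is constant. A job is \emph{at rest} if its age is an endpoint of a stretch.

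\begin{lemma} \label{lem:charge}
For any policy or procedure and any time $t$,
\begin{equation} \label{eq:charge}
	\E\big[R_j(x_j(t) \wedge \delta)\big] ~\le~ \E\Big[\int_0^\infty \big(x_j(t) \wedge X_j(\theta)\big)\, d\theta\Big],
\end{equation}
with equality if job $j$ is almost surely at rest at time $t$. Moreover, $\int_0^\infty \E[X_j(\theta)]\, d\theta \le w_j$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:basic} and independence, we may assume that $\alpha := x_j(t) \wedge \delta$ is a stopping time of job $j$. Applying \eqref{eq:BEK} at $0$ and at $\alpha$ gives
$$
	\E[R_j(\delta)] ~=~ \E\int_0^\delta \rho_j(a)\,da,
	\qquad
	\E[R_j(\delta) - R_j(\alpha)] ~\ge~ \E\int_\alpha^\delta \rho_j(a)\,da.
$$
If the job is at rest, then $\alpha = \delta$ or $L_j(\alpha) = \rho_j(\alpha)$, and the second relation is an equality. We subtract and use $\int_0^\alpha \rho_j(a)\,da = \int_0^\infty (\alpha \wedge X_j(\theta))\,d\theta$. The last claim follows from the first relation.
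\end{proof}

The integrand in \eqref{eq:charge}, summed over the jobs, can be made large for all $\theta$ at once. Take a set of jobs that are all at rest. A \emph{greedy phase} for this set has two parts. In the first part, a piecewise constant and possibly random number of machines, at most $m$, is offered. Among the jobs of age less than $\delta$, these machines serve those with the largest current densities, with ties broken by job number. The second part lasts for time $\delta$ and has all $m$ machines. It completes the stretches that have been started, and starts no others.

\begin{lemma} \label{lem:greedy}
All jobs of the set are at rest at the end of a greedy phase. If the machine time offered in the first part is at least $c + m\delta$, then, for every $\theta \ge 0$, the phase performs either all the remaining work of density greater than $\theta$, or at least an amount $c$ of it.
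\end{lemma}

\begin{proof}
A job that starts a stretch is among the first $m$ in the priority order. It stays there until the stretch ends, since the priorities of the other jobs can only fall. So at most $m$ stretches are in progress after the first part, and each has length at most $\delta$.

Suppose that some job $j$ still has work of density greater than $\theta$ at the end. Whenever $j$ was not served in the first part, every offered machine did work of density greater than $\theta$. Job $j$ was served for less than time $\delta$, during which at most $m\delta$ machine time was offered.
\end{proof}

\begin{proposition} \label{prop:warm}
For every instance and every rational $\Delta > 0$, there is a polynomial-time procedure of length $3\Delta$ that serves only jobs with $r_j < \Delta$, and whose expected unfinished weight at the end is at most $U^\pi(\Delta)$ for every policy $\pi$.
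\end{proposition}

\begin{proof}
Take $\delta = \Delta$, and run a greedy phase for the jobs with $r_j < \Delta$, offering all machines for time $2\Delta$. Put $A(\theta) := \sum_{r_j < \Delta} X_j(\theta)$. By Lemma \ref{lem:greedy} with $c = m\Delta$ and the equality case of Lemma \ref{lem:charge}, the expected prize collected is at least
$$
	\E\int_0^\infty \min\{m\Delta, A(\theta)\}\, d\theta.
$$
Under $\pi$, the ages at time $\Delta$ are at most $\Delta$, their sum is at most $m\Delta$, and they vanish for the other jobs. By \eqref{eq:charge}, the same expression is an upper bound for $\mu^\pi([0,\Delta])$.
\end{proof}

\subsection{Discussion and examples}

Proposition \ref{prop:warm} loses a factor in time but nothing in weight. This matters because $U^\pi(\Delta)$ can be an arbitrarily small fraction of the total weight, so that collecting $(1-\eps)\mu^\pi([0,\Delta])$ would not be enough. On the other hand, densities alone do not lead to an approximation scheme.

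\begin{example}
Take $g(t) = t$, two machines and three jobs released at time $0$, with known sizes $1,1,2$ and weights $11,11,20$. Serving by density starts the two short jobs first and costs $11+11+60 = 82$. Giving the long job its own machine costs $11+22+40 = 73$. Jobs that carry a large share of the weight will therefore be treated separately.
\end{example}

\begin{example} \label{ex:preempt}
Take $g(t) = t$, one machine and $n$ jobs of weight $1$ released at time $0$. Each has size $n^2$ with probability $1/n$, and size $1$ otherwise. Every non-preemptive policy costs at least $n^3/2$. With preemption, one can serve each job for one unit and then finish the $N$ long ones. This costs at most $n^2 + n^2\,\E[N(N+1)/2] \le 5n^2/2$.
\end{example}

\section{A finite-horizon version and its approximation}
\label{sec:finite}

We now observe the unfinished weight at a bounded number of dates. We allow slightly more time than the competing policy has, and an error proportional to the total weight.

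\begin{theorem} \label{thm:finite}
Let $1/\eps$ and $B$ be positive integers, and let $\eta \in (0,1)$ be rational. Consider an instance of total weight $w$, and rational numbers $\Delta > 0$ and $\lambda_1,\dots,\lambda_B \ge 0$. There is a randomized procedure made of $B$ periods of length $(1+5\eps)\Delta$, which in period $h$ serves only jobs with $r_j < h\Delta$, and such that the unfinished weights $u_h$ at the ends of the periods satisfy
\begin{equation} \label{eq:finite}
	\sum_{h=1}^B \lambda_h\, \E[u_h] ~\le~ \sum_{h=1}^B \lambda_h \big(U^\pi(h\Delta) + \eta w\big)
	\quad \mbox{for every policy}~\pi.
\end{equation}
Its running time is a function of $(\eps,B,\eta)$ times a fixed polynomial in the size of the data.
\end{theorem}

There is nothing to prove if $w = 0$ or if all $\lambda_h$ vanish. By scaling, we assume throughout this section that $\Delta = w = \sum_h \lambda_h = 1$. Job $j$ is then \emph{available} from period $h_j := \lfloor r_j \rfloor + 1$ on. It suffices to consider a deterministic policy $\pi$, with ages $x$. Put
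$$
	\Gamma^\pi ~:=~ \sum_{h=1}^B \lambda_h\, \E\Big[\sum_j R_j(x_j(h))\Big].
$$
The \emph{gain} of a procedure is $\sum_h \lambda_h (1 - \E[u_h])$, and \eqref{eq:finite} asks for a gain of at least $\Gamma^\pi - \eta$. We distinguish two cases, according to whether $m$ is smaller than
$$
	m_0 ~:=~ \big\lceil 2B/(\eps^3\eta) \big\rceil.
$$
We write $\lceil a \rceil_\kappa$ for the least multiple of $\kappa$ that is at least $a$.

\subsection{Few machines: reduction to a control problem}

Let $m < m_0$. We fix the constants
$$
	\delta := \frac{\eps\eta^2}{128B^2}, \qquad
	K := \Big\lceil \frac{4m_0B}{\delta\eta} \Big\rceil, \qquad
	\gamma := \frac{\eps}{K}, \qquad
	\kappa := \gamma^2.
$$
Then $\delta \le \eps$, the number $1/\gamma = \gamma/\kappa$ is an integer, and $K\kappa = \eps\gamma$. A job is \emph{heavy} if $w_j > 1/K$, and \emph{light} otherwise. There are fewer than $K$ heavy jobs. We apply Section \ref{subsec:decoupling}, with this $\delta$, to the light jobs, and set
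$$
	A_i(\theta) ~:= \sum_{j~\mathrm{light},~ h_j \le i} X_j(\theta),
	\qquad
	\Ab_i(\theta) ~:=~ \E[A_i(\theta)], \qquad i = 0,\dots,B.
$$
For a vector of capacities $c = (c_1,\dots,c_B)$, the response of the light jobs is
\begin{equation} \label{eq:G}
	G_h(c,A) ~:=~ \int_0^\infty \min_{0 \le i \le h} \big\{A_i(\theta) + c_{i+1} + \dots + c_h\big\}\, d\theta.
\end{equation}

Let us describe the control problem, in which only the heavy jobs are random. Each period is divided into $1/\gamma$ slots. At the start of period $h_j$, the heavy job $j$ gets a head start: its age is raised from $0$ to $\gamma$. At the start of each slot, the controller knows the paths of the heavy jobs up to their present ages. It raises the ages of the available heavy jobs by increments
$$
	y_j \in \{0,\kappa,2\kappa,\dots,\gamma\}, \qquad \mbox{subject to}~~ \sum_j y_j \le (m+\eps)\gamma.
$$
Let $Y_h$ be the sum of the increments in period $h$, head starts excluded, and put
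$$
	c_h ~:=~ m + 2\eps - Y_h ~\ge~ \eps.
$$
With $z_j(h)$ the age of the heavy job $j$ at the end of period $h$, the value of the problem is
\begin{equation} \label{eq:control}
	V^C ~:=~ \sup~ \E\Big[\sum_{h=1}^B \lambda_h \Big(\sum_{j~\mathrm{heavy}} R_j(z_j(h)) + G_h(c,\Ab)\Big)\Big],
\end{equation}
where the supremum is over the strategies of the controller.

\begin{proposition} \label{prop:reduction}
$\mathrm{(i)}$ For every policy $\pi$, one has $\Gamma^\pi \le V^C + \eta/2$.

$\mathrm{(ii)}$ Any strategy with expected payoff $v$ in \eqref{eq:control}, randomized or not, yields a procedure with $B$ periods of length $1+5\eps$ that serves only available jobs and has gain at least $v - \eta/4$.
\end{proposition}

We first justify the use of $\Ab$ in place of $A$. The capacities in the next lemma may depend on the light jobs in any way.

\begin{lemma} \label{lem:conc}
For every random vector $c$ with values in $[\eps,\infty)^B$ and every $h$,
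$$
	\big|\E[G_h(c,A)] - \E[G_h(c,\Ab)]\big| ~\le~ \eta/4.
$$
\end{lemma}

\begin{proof}
By Lemma \ref{lem:charge}, $\int_0^\infty \Ab_B(\theta)\,d\theta \le 1$. As $\Ab_B$ is nonincreasing, $\Ab_B(\theta) \le 1/\theta$. The $X_j(\theta)$ are independent with values in $[0,\delta]$, so $\mathrm{Var}(A_i(\theta)) \le \delta\Ab_B(\theta)$.

The two integrands in \eqref{eq:G} differ by at most $\sum_{i=1}^B |A_i(\theta) - \Ab_i(\theta)|$. By the Cauchy--Schwarz inequality, the range $\theta \le 2/\eps$ contributes at most
$$
	B\int_0^{2/\eps} \sqrt{\delta\Ab_B(\theta)}\, d\theta ~\le~ B\sqrt{2\delta/\eps} ~=~ \eta/8.
$$
For $\theta > 2/\eps$ we have $\Ab_h(\theta) \le \eps/2$, while every term with $i < h$ in the minimum is at least $\eps$. Hence the integrand for $\Ab$ equals $\Ab_h(\theta)$, and the integrand for $A$ lies between $A_h(\theta) \wedge \eps$ and $A_h(\theta)$. Since $(z - \eps/2)^+ \le z^2/(2\eps)$ for all real $z$, their expectations differ by at most
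$$
	\E\big[(A_h(\theta) - \eps)^+\big] ~\le~ \frac{\mathrm{Var}(A_h(\theta))}{2\eps} ~\le~ \frac{\delta\Ab_B(\theta)}{2\eps}.
$$
This range contributes at most $\delta/(2\eps) \le \eta/8$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reduction}]
$\mathrm{(i)}$ Number the slots $1,\dots,B/\gamma$, and give the heavy job $j$ the increment
$$
	\lceil x_j(i\gamma) \rceil_\kappa - \lceil x_j((i-1)\gamma) \rceil_\kappa
$$
in slot $i$. It lies in $\{0,\kappa,\dots,\gamma\}$, and it vanishes before period $h_j$ because $h_j - 1 \le r_j$. The increments of one slot add up to at most $m\gamma + K\kappa = (m+\eps)\gamma$.

We claim that, for fixed paths of the light jobs, this is a strategy of the controller. At the start of slot $i$, an available heavy job has age
$$
	\gamma + \lceil x_j((i-1)\gamma) \rceil_\kappa ~\ge~ x_j(i\gamma),
$$
and an unavailable one has $x_j(i\gamma) = 0$. By Definition \ref{def:policy}(ii), what the controller has seen therefore determines $x$ on $[0,i\gamma]$, which proves the claim. The heavy jobs are independent of the light ones, so these increments have expected payoff at most $V^C$. They also satisfy $z_j(h) \ge x_j(h)$.

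We turn to the light jobs. By telescoping, $Y_h$ exceeds the service that $\pi$ gives to the heavy jobs during $[h-1,h]$ by at most $K\kappa \le \eps$. So $\pi$ gives at most $c_h$ to the light jobs during this interval. Up to time $i$, it serves only jobs with $h_j \le i$. Hence, for $0 \le i \le h$,
$$
	\sum_{j~\mathrm{light}} x_j(h) \wedge X_j(\theta) ~\le~ A_i(\theta) + c_{i+1} + \dots + c_h.
$$
At most $mB/\delta$ light jobs exceed the age $\delta$ by time $B$, and their total weight is at most $mB/(\delta K) \le \eta/4$. Lemmas \ref{lem:charge} and \ref{lem:conc} now give
$$
	\E\Big[\sum_{j~\mathrm{light}} R_j(x_j(h))\Big] ~\le~ \E[G_h(c,A)] + \frac\eta4 ~\le~ \E[G_h(c,\Ab)] + \frac\eta2.
$$
Adding the heavy jobs and averaging over $h$ proves (i).

\vspace{0.5em}
\noindent $\mathrm{(ii)}$ Period $h$ of the procedure has three steps.

The first step has length $\eps = K\gamma$. One machine gives the head starts to the heavy jobs with $h_j = h$.

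The second step consists of $1/\gamma$ slots of length $(1+3\eps)\gamma$. In each slot, the increments chosen by the strategy are known in advance. Each is at most the length of the slot, and their sum is at most $m$ times this length. They can thus be scheduled by McNaughton's rule \cite{McN}: fill the machines one after another, and move to the next machine the part of a job that does not fit. The machines left idle are offered to the first part of a greedy phase for the available light jobs. The machine time offered in the whole step is
$$
	m(1+3\eps) - Y_h ~\ge~ c_h + m\eps ~\ge~ c_h + m\delta.
$$

The third step has length $\eps \ge \delta$ and contains the second part of the greedy phase.

Let $P_h(\theta)$ be the amount of light work of density greater than $\theta$ done by the end of period $h$. By Lemma \ref{lem:greedy}, all light jobs are then at rest, and
$$
	P_h(\theta) ~\ge~ \min\{A_h(\theta),\, P_{h-1}(\theta) + c_h\}, \qquad P_0(\theta) = 0.
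$$
By induction, $P_h(\theta)$ is at least the integrand in \eqref{eq:G}. By the equality case of Lemma \ref{lem:charge} and by Lemma \ref{lem:conc}, the expected prize collected from the light jobs by the end of period $h$ is
$$
	\E\int_0^\infty P_h(\theta)\,d\theta ~\ge~ \E[G_h(c,A)] ~\ge~ \E[G_h(c,\Ab)] - \frac\eta4.
$$
The heavy jobs yield exactly the prizes counted in \eqref{eq:control}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite} for $m < m_0$]
Problem \eqref{eq:control} has $B/\gamma$ stages, with at most $(1+1/\gamma)^K$ actions at each. Its payoff lies in $[0,1]$, because $G_h(c,\Ab) \le \int_0^\infty \Ab_h(\theta)\,d\theta$ is at most the weight of the light jobs. The $\Ab_i$ are step functions with polynomially many steps, computed from the trees. Thus both a transition and the payoff take polynomial time. Lemma \ref{lem:sampling} gives a strategy with expected payoff at least $V^C - \eta/4$ within the required running time. By Proposition \ref{prop:reduction}, the resulting procedure has gain at least $V^C - \eta/2 \ge \Gamma^\pi - \eta$.
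\end{proof}

\subsection{Many machines: a multiple stopping relaxation}

Let $m \ge m_0$. We now divide each period into $1/\eps$ slots, and put $\kappa := \eps/n$. A \emph{plan} for job $j$ is an ordered sequence of stopping times of this job,
$$
	0 = \tau_{j,0} \le \tau_{j,1} \le \dots \le \tau_{j,B/\eps}.
$$
Their values must be multiples of $\kappa$, with $\tau_{j,i} - \tau_{j,i-1} \le \eps$, and with $\tau_{j,i} = 0$ for $i\eps \le h_j - 1$. A plan may be drawn at random, independently of the path of its job. Consider the problem of choosing one plan for each job so as to
\begin{equation} \label{eq:LP}
	\mbox{maximize}~~ \sum_{h=1}^B \lambda_h \sum_j \E\big[R_j(\tau_{j,h/\eps})\big]
	\quad \mbox{subject to}~~ \sum_j \E[\tau_{j,i} - \tau_{j,i-1}] \le (m+1)\eps ~~\mbox{for all}~ i.
\end{equation}

\begin{lemma} \label{lem:LP}
The value of \eqref{eq:LP} is at least $\Gamma^\pi$. Optimal plans can be computed in time polynomial in $B/\eps$ and in the size of the data.
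\end{lemma}

\begin{proof}
By Lemma \ref{lem:basic}, $\tau_{j,i} := \lceil x_j(i\eps) \rceil_\kappa$ is a plan for job $j$, with the other jobs serving as coins. The increments in one slot add up to at most $m\eps + n\kappa = (m+1)\eps$, and $\tau_{j,h/\eps} \ge x_j(h)$. This proves the first claim.

A plan is a strategy in an acyclic Markov decision process of polynomial size. The state consists of the slot, the age, the current node and the service received in the slot. The two actions are to serve the job for time $\kappa$, when this is allowed, and to pass to the next slot. The probabilities of the state--action pairs satisfy linear flow equations. Conversely, any nonnegative solution of these equations is realized by choosing each action with probability proportional to its flow. The objective and the constraints in \eqref{eq:LP} are linear in these variables, so that \eqref{eq:LP} is a linear program.
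\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite} for $m \ge m_0$]
Take optimal plans, with independent coins for different jobs. The \emph{current slot} of job $j$ at age $a$ is the least $i$ with $\tau_{j,i} > a$, if there is one. It is known at that age. During period $h$, consider the jobs whose current slot belongs to period $h$. Serve the $m$ among them with the earliest current slots, or all of them if there are fewer. Ties are broken by job number.

The load $\sum_j (\tau_{j,i} - \tau_{j,i-1})$ of slot $i$ is a sum of independent variables in $[0,\eps]$. Its mean is at most $(m+1)\eps \le (1+\eps)m\eps$, and its variance is at most $2m\eps^2$. Let $E$ be the event that all loads are at most $(1+2\eps)m\eps$. Chebyshev's inequality gives
$$
	\P[E^c] ~\le~ \frac{B}{\eps} \cdot \frac{2}{m\eps^2} ~\le~ \eta.
$$

We claim that, on $E$, every job $j$ reaches the age $\tau_{j,h/\eps}$ by the end of period $h$. Assume this for period $h-1$. Measure time from the start of period $h$, and number its slots $1,\dots,1/\eps$. Suppose that job $j$ waits at time $t$ with current slot $i$. Then at least $m$ jobs have a current slot at most $i$. Current slots never decrease, so the same was true throughout $[0,t]$, and all machines have been working on the slots $1,\dots,i$. Thus $t \le i(1+2\eps)\eps$. Job $j$ needs at most $(1/\eps - i + 1)\eps$ more service in this period. Considering its last wait, we see that it is done by time
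$$
	i(1+2\eps)\eps + (1/\eps - i + 1)\eps ~\le~ 1 + 3\eps.
$$
A job that never waits is done by time $1$. This proves the claim.

As the total weight is $1$, the gain is at least the value of \eqref{eq:LP} minus $\P[E^c]$. Lemma \ref{lem:LP} concludes the proof.
\end{proof}

\section{From the finite horizon to the original problem}
\label{sec:proof}

The policy alternates between the procedures of Proposition \ref{prop:warm} and Theorem \ref{thm:finite}, on time scales that grow by a large constant factor. The first procedure makes the additive error of the second one small compared with the optimal cost.

\begin{proof}[Proof of Theorem \ref{thm:main}]
$\mathrm{(i)}$ We first define the policy. After a change of the time unit, which preserves Assumption \ref{assum:g}, all durations and release dates are integers. Then every $\mu^\pi$ is carried by $[1,\infty)$. Let $b = 1/\eps$ be an integer with $b \ge 5$, and put
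$$
	B := 2^b, \qquad \beta := 1+5\eps \le 2, \qquad \eta := \eps\,(6B)^{-p}.
$$
Draw $\zeta$ uniformly from $\{1,\dots,b\}$, and let $\Delta_k := 2^{-\zeta}B^k$ for $k \ge 0$. Define the dates
$$
	t_{0,0} := 3\Delta_0, \qquad
	t_{k,h} := t_{k,0} + h\beta\Delta_k ~~(1 \le h \le B), \qquad
	t_{k+1,0} := t_{k,B+1} := t_{k,B} + 3\Delta_{k+1}.
$$
Since $t_{k+1,0} \le t_{k,0} + 5\Delta_{k+1}$ and $B \ge 6$, induction gives
\begin{equation} \label{eq:dates}
	3\Delta_k ~\le~ t_{k,0} ~\le~ 6\Delta_k.
\end{equation}
Let $\lambda_{k,h} := g(t_{k,h+1}) - g(t_{k,h})$ for $0 \le h \le B$.

Round $k$ has two parts. During $[t_{k,0} - 3\Delta_k,\, t_{k,0}]$, we apply Proposition \ref{prop:warm} to the current residual instance, with $\Delta = \Delta_k$. During $[t_{k,0},t_{k,B}]$, we apply Theorem \ref{thm:finite} to the new residual instance, with $\Delta = \Delta_k$ and with the numbers $\lambda_{k,1},\dots,\lambda_{k,B}$.

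No job is served before its release date. Indeed, $r_j < \Delta_0$ implies $r_j = 0$. For $k \ge 1$, round $k$ starts at time $t_{k-1,B} \ge \Delta_k$. Period $h$ of round $k$ starts at time $t_{k,h-1} \ge h\Delta_k$.

\vspace{0.5em}
\noindent $\mathrm{(ii)}$ We next bound the running time. Once $\Delta_k$ exceeds the largest release date plus the sum of all durations, some policy for the residual instance leaves no weight at time $\Delta_k$. By Proposition \ref{prop:warm}, our policy has then collected all prizes by time $t_{k,0}$, and it stops. The number of rounds is therefore polynomial in the input size. Every switching time and every age at a switching time is an integer multiple of $1/(nq)$, for an integer $q$ that depends only on $(\eps,p)$. So the residual instances keep polynomial size, and the running time is as claimed.

\vspace{0.5em}
\noindent $\mathrm{(iii)}$ Fix $\zeta$, and denote by $J_\zeta$ and $\Uh$ the cost and the expected unfinished weight of our policy. Let $w := \sum_j w_j$. Postponing each prize to the next of our dates and summing by parts, we obtain
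$$
	J_\zeta ~\le~ g(t_{0,0})\,w + \sum_{k \ge 0} \sum_{h=0}^B \lambda_{k,h}\, \Uh(t_{k,h}).
$$
Let $\pi$ be any deterministic policy. At the start of each part of a round, we condition on the past, and we compare with the policy that Lemma \ref{lem:basic}(ii) derives from $\pi$ for the residual instance. After taking expectations, Proposition \ref{prop:warm} and Theorem \ref{thm:finite} give
$$
	\Uh(t_{k,0}) ~\le~ U^\pi(\Delta_k),
	\qquad
	\sum_{h=1}^B \lambda_{k,h}\,\Uh(t_{k,h}) ~\le~ \sum_{h=1}^B \lambda_{k,h}\big(U^\pi(h\Delta_k) + \eta\,\Uh(t_{k,0})\big).
$$
Writing $U^\pi(s) = \int \one_{\{s<C\}}\,\mu^\pi(dC)$, we deduce that
\begin{equation} \label{eq:Jzeta}
	J_\zeta ~\le~ \int \big(\Phi(C) + \eta\,\Psi(C)\big)\, \mu^\pi(dC),
\end{equation}
where
$$
	\Phi(C) := g(t_{0,0}) + \sum_{k \ge 0}\sum_{h=0}^B \lambda_{k,h}\, \one_{\{(h \vee 1)\Delta_k < C\}},
	\qquad
	\Psi(C) := \sum_{k \ge 0}\sum_{h=1}^B \lambda_{k,h}\, \one_{\{\Delta_k < C\}}.
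$$
Let $C \ge 1$. Since $\Delta_0 < 1$, there are unique $k \ge 0$ and $h \in \{1,\dots,B-1\}$ with $h\Delta_k < C \le (h+1)\Delta_k$. Write $\Delta(C) := \Delta_k$. The sum defining $\Phi(C)$ telescopes to $g(t_{k,h+1})$, and $\Psi(C) \le g(t_{k+1,0})$. By \eqref{eq:dates}, we have $t_{k,h+1} \le \beta C + 8\Delta(C)$ and $t_{k+1,0} \le 6BC$. Assumption \ref{assum:g} then yields
\begin{equation} \label{eq:PhiPsi}
	\Phi(C) ~\le~ \Big(\beta + \frac{8\Delta(C)}{C}\Big)^p g(C),
	\qquad
	\eta\,\Psi(C) ~\le~ \eta\,(6B)^p g(C) ~=~ \eps\, g(C).
\end{equation}

\noindent $\mathrm{(iv)}$ It remains to average over $\zeta$. For fixed $C$, the $b$ possible values of $\Delta(C)$ are distinct powers of $2$ smaller than $C$. Their sum is less than $2C$, so the mean of $\Delta(C)/C$ is at most $2\eps$. The number $z := \beta + 8\Delta(C)/C$ thus lies in $[1,10]$ and has mean at most $1+21\eps$. By convexity, $z^p \le 1 + 10^p(z-1)$ on this interval. From \eqref{eq:Jzeta} and \eqref{eq:PhiPsi} we obtain
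$$
	J(\hat\pi) ~\le~ \big(1 + 22 \cdot 10^p\,\eps\big)\, J(\pi).
$$
The policy $\hat\pi$ does not depend on $\pi$, and $V$ is the infimum over deterministic policies. Replacing $\eps$ by a small enough fraction of it completes the proof.
\end{proof}

\section{Conclusion}

We have given an efficient approximation scheme for preemptive stochastic scheduling with release dates on identical machines, for arbitrary distributions with finite support. The Bank--El Karoui representation enters twice. It turns the multiplicative problem into an additive one, and it replaces the light jobs by a deterministic function of the capacity left to them.

The function $f$ in Theorem \ref{thm:main} is a tower of exponentials of bounded height, so the scheme is not practical as it stands. It also uses the data of jobs before their release, and therefore does not improve the online ratio $2$ of \cite{MV14}. Another question concerns jobs whose total weight is random and is learned during service. A light job could then become heavy, and our reduction to a control problem would no longer apply.

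\appendix

\section{Appendix}

\subsection{The Bank--El Karoui representation on a tree}

The following is an elementary case of the representation in \cite{BEK}; see \cite{BF,HTZ} for discrete-time versions. We prove it because we also need to compute the process. We consider one job and omit its index.

\begin{theorem} \label{thm:BEK}
For every rational $\delta > 0$, there is an adapted process $L \ge 0$ on $[0,\delta]$ that is nondecreasing while the job stays in one node, and that satisfies \eqref{eq:BEK}. Its values at the entries into the nodes can be computed in polynomial time.
\end{theorem}

\begin{proof}
For $a \in [0,\delta]$, let $a' > a$ be the age at which the current node is left, with $a' = \infty$ at a leaf. It is $\Fc_a$-measurable. For $\theta \ge 0$, put $Z^\theta_a := 0$ if $a' > \delta$, and otherwise
$$
	Z^\theta_a ~:=~ \Big(\E\big[R(a') - R(a) + Z^\theta_{a'} \,\big|\, \Fc_a\big] - \theta\,(a'-a)\Big)^+.
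$$
This is the value of continuing for an agent who collects the prizes, pays $\theta$ per unit of service and may quit at any age. By backward induction on the tree, $\theta \mapsto Z^\theta_a$ is continuous, nonincreasing and piecewise linear, it vanishes for large $\theta$, and $Z^0_a = \E[R(\delta) - R(a) \,|\, \Fc_a]$. Define
$$
	L(a) ~:=~ \min\{\theta \ge 0 : Z^\theta_a = 0\}.
$$
On $[a,a') \cap [0,\delta]$, the map $s \mapsto Z^\theta_s$ is nondecreasing, and hence so is $L$.

For $a' \le \delta$ and all but finitely many $\theta$,
$$
	-\partial_\theta Z^\theta_a ~=~ \one_{\{\theta < L(a)\}}\Big(a' - a + \E\big[-\partial_\theta Z^\theta_{a'} \,\big|\, \Fc_a\big]\Big).
$$
For $a' > \delta$, we have $L = 0$ on $[a,\delta]$. Another backward induction therefore gives
$$
	-\partial_\theta Z^\theta_a ~=~ \E\Big[\int_a^\delta \one_{\{\theta < \min_{[a,s]} L\}}\, ds \,\Big|\, \Fc_a\Big].
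$$
Integrating over $\theta \in (0,\infty)$ proves \eqref{eq:BEK} at the age $a$. It extends to stopping times, since these take finitely many values.

The breakpoints of $\theta \mapsto Z^\theta_a$ are among $L(a)$ and the values of $L$ at the entries into later nodes. On each piece, the function equals $\E[R(\tau) - R(a) - \theta(\tau-a) \,|\, \Fc_a]$, where $\tau$ is $a$ or the first entry into some set of nodes. The number of pieces and the sizes of their coefficients are thus polynomial, and the recursion can be carried out in polynomial time.
\end{proof}

\subsection{Sampling in a control problem with few stages}

The next lemma is a crude finite-horizon form of the method of \cite{KMN}.

\begin{lemma} \label{lem:sampling}
Consider a finite Markov decision problem with $D$ stages, at most $M$ actions in each state and a terminal payoff in $[0,1]$. For every integer $N \ge 1$, there is a randomized strategy whose expected payoff is within $2D^2M^D/\sqrt N$ of the optimum. It uses $O(D^2(MN)^D)$ simulated transitions and payoff evaluations.
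\end{lemma}

\begin{proof}
Let $Q_d(s,y)$ be the optimal expected payoff after taking action $y$ in state $s$ with $d$ stages left. Let $\widehat V_0$ be the payoff. Recursively, let $\widehat Q_d(s,y)$ be the average of $\widehat V_{d-1}$ over $N$ independently simulated successors, and let $\widehat V_d(s) := \max_y \widehat Q_d(s,y)$. The errors
$$
	e_d ~:=~ \max_s \E\Big[\max_y \big|\widehat Q_d(s,y) - Q_d(s,y)\big|\Big], \qquad e_0 := 0,
$$
satisfy $e_d \le M(N^{-1/2} + e_{d-1})$. Hence $e_d \le dM^d/\sqrt N$. At each stage, the strategy draws new samples and takes an action that maximizes $\widehat Q_d$. This lowers the optimal expected payoff by at most $2e_d$ on average, and we sum over the stages.
\end{proof}

\end{document}
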